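\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thmm}{Theorem}
\newtheorem{ass}{Assumption}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathfrak e}
\newcommand{\mm}{\mathfrak m}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Heat equation]{The heat equation for a weakly interacting anharmonic chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a ring of $N$ pinned anharmonic oscillators with coupling $\ve$,
perturbed by a noise that conserves each kinetic energy. For fixed $N$ and
$\ve\to0$, Liverani and Olla derived a non-gradient Ginzburg--Landau dynamics
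for the energies. We reach the macroscopic scale. If the coupling is harmonic
and the pinning is convex and asymptotically quadratic, the energy profile at
time $N^2\ve^{-2}t$ converges in probability to the solution of a nonlinear
heat equation as $\ve\to0$ and $N\to\infty$, with no relation between the two.
For a larger class of potentials we prove that the Green--Kubo conductivity is
$\ve^2\kappa+o(\ve^2)$, where $\kappa>0$ is the Ginzburg--Landau conductivity,
as conjectured by Bernardin, Huveneers, Lebowitz, Liverani and Olla.
\end{abstract}
\maketitle

\section{Introduction}

On diffusive scales, the energy of a pinned anharmonic chain is expected to
solve a nonlinear heat equation \cite{BLR}. This is open even when an energy
conserving noise acts on the velocities. The current is not a gradient, the
noise is too degenerate for Varadhan's non-gradient method \cite{Va}, and the
entropy does not control the large energies that appear in the current.

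For harmonic chains the current decomposes explicitly \cite{BO05}. The heat
equation is known in several such models \cite{Be,Si,CLO}, although for pinned
chains with velocity flips a law of large numbers was obtained only recently
\cite{KOS}. For anharmonic chains, equilibrium fluctuations are understood when
the noise also moves the positions \cite{OS}. With noise on the velocities only,
the Green--Kubo formula is known to converge and to obey some bounds \cite{BO11}.

Liverani and Olla \cite{LO} proposed to separate the limit in time from the limit
in space. They proved that, for a \emph{fixed} number of oscillators with
coupling $\ve\to0$, the energies converge on the time scale $\ve^{-2}$ to a
conservative Ginzburg--Landau diffusion; see \cite{DL} for a deterministic
analogue. The passage from this diffusion to the heat equation was left open,
and the preprint \cite{LOS} treats its equilibrium fluctuations. Even a complete
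two step derivation would only concern couplings that are extremely small in
terms of the size of the chain. For the opposite order of limits, it is
conjectured in \cite{BHLLO}, on the basis of a formal expansion, that the
Green--Kubo conductivity divided by $\ve^2$ converges to the Ginzburg--Landau
conductivity.

In this paper we derive the nonlinear heat equation directly from the dynamics
of \cite{LO}, out of equilibrium, along \emph{any} sequence $\ve\to0$,
$N\to\infty$. We also prove the conjecture of \cite{BHLLO} for this dynamics.
Both results are for chains, under the assumptions of Section \ref{sec:model}.
We do not obtain the heat equation at fixed $\ve$.

Since $N$ may be arbitrarily large compared with $1/\ve$, an expansion in $\ve$
cannot be truncated: a generic remainder is multiplied by $N$. We therefore
construct an \emph{exact} decomposition of the current into a gradient, a time
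derivative, and a small term in the range of the noise. The basic observation
is that the Hamiltonian vector fields of two neighbouring sites have a
commutator that exchanges kinetic energy. This gives explicit exact identities,
which we correct by local flows coming from the Ginzburg--Landau problem. The
same commutator, applied to a non-local function, bounds the second moment of
the energy and so controls the large energies.

The framework is the entropy method of \cite{GPV,KL}. Proposition
\ref{prop:closed} is a version of Varadhan's theorem on closed forms, and we
take from \cite{Va,OS,LOS} the idea of averaging over the position of the
boundary. Our proof of it uses a truncation and an $L^1$ Poincar\'e inequality
in place of the spectral gap. The use of commutators to identify stationary
states goes back to \cite{FFL}.

Sections \ref{sec:model} and \ref{sec:res} contain the model and the results.
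Section \ref{sec:proof} proves the theorems from two propositions, which are
established in Sections \ref{sec:comm}--\ref{sec:corr}.

\section{The model}\label{sec:model}

At each site $x\in\mathbb Z/N\mathbb Z$ there is an oscillator
$(q_x,p_x)\in\R^2\times\R^2$. Set
\[
k_x=\tfrac12|p_x|^2,\quad e_x=k_x+U(q_x),\quad r_x=q_{x+1}-q_x,\quad
H_\ve=\sum_x\big(e_x+\ve V(r_x)\big).
\]
With $p^\perp$ the rotation of $p$ by $\pi/2$, let
\[
A_x=p_x\cdot\partial_{q_x}-\partial_{q_x}H_\ve\cdot\partial_{p_x},\qquad
A=\sum_xA_x,\qquad X_x=p_x^\perp\cdot\partial_{p_x}.
\]
For a fixed $\sigma>0$, the generator is the one of \cite{LO},
\[
L=A+\sigma^2\sum_xX_x^2=L_0+\ve L_* .
\]
We write $A_x^0$, $A^0$ for the fields at $\ve=0$, and $\tau_x$ for the shifts.

\begin{ass}\label{a1}
$U$ and $V$ are smooth, vanish at $0$ together with their gradients, and have
bounded derivatives of every order $\ge2$. Moreover $V$ is even, and
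$\nabla^2U\ge c\,\mathrm{Id}$ and $\Delta V\ge c$ for some $c>0$.
\end{ass}

This is assumed throughout, and $\ve$ is so small that $H_\ve$ is uniformly
convex and comparable to $\sum_xe_x$. For the nonlinear equation we need more.

\begin{ass}\label{a2}
$V(r)=\frac12|r|^2$, and $\nabla^2U(q)\to c_\infty\mathrm{Id}$ as $|q|\to\infty$.
\end{ass}

An example is the $\phi^4$ chain softened at large amplitude,
$U(q)=\frac12|q|^2+b|q|^4/(1+b'|q|^2)$, for any $b,b'>0$.

It is convenient to use the local energy $\mathcal E_x=e_x+\ve v_x$ and the
current $j_x$ given by
\begin{align*}
v_x&=\tfrac12\big[V(r_{x-1})+V(r_x)+2V(q_x)-V(q_{x-1})-V(q_{x+1})\big],\\
j_x&=-\tfrac12\big[(\nabla V(r_x)+\nabla V(q_x))\cdot p_x
 +(\nabla V(r_x)-\nabla V(q_{x+1}))\cdot p_{x+1}\big].
\end{align*}
Then $\sum_x\mathcal E_x=H_\ve$, and
\begin{equation}\label{eq:cons}
L\mathcal E_x=\ve(j_{x-1}-j_x),\qquad |j_x|\le C\sqrt{e_xe_{x+1}} .
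\end{equation}
The usual current $-\frac12\nabla V(r_x)\cdot(p_x+p_{x+1})$ differs from $j_x$
by $\frac12L(V(q_x)-V(q_{x+1}))$. This changes neither the total current
$\mathcal J=\sum_xj_x$ nor the coefficient $\gamma^2$ below.

Let $m_{\ve,T}$ be the Gibbs measure on the ring at temperature $T$. Let $m_T$
be the product Gibbs measure of the uncoupled infinite chain, concentrated on
the origin if $T=0$. We write $\bar F(T)=m_T(F)$. The mean energy $\bar e(T)$
is increasing and comparable to $T$. Under $m_T$ the energies are independent,
with a density $\rho(a)$ proportional to $Z(a)e^{-a/T}$, where
$Z(a)=2\pi|\{U\le a\}|$. By convexity, $Z(a)\asymp a$ and $0\le aZ'/Z\le2$.
We denote by $\la\cdot\ra$ the expectation over the energies $(a_x)$, and by
$\mu$ the microcanonical expectation given all the $e_x=a_x$. Under $\mu$,
each $q_x$ is uniform in $\{U\le a_x\}$.

\section{The results}\label{sec:res}

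Let $D_x=\partial_{a_{x+1}}-\partial_{a_x}$. Up to normalisation, the limit
process of \cite{LO} has Dirichlet form $\sum_x\la\gamma_x^2(D_xg)^2\ra$, where
\[
\gamma_x^2=\gamma^2(a_x,a_{x+1})=\mu\big(j_x(-L_0)^{-1}j_x\big).
\]
Its conductivity is
\begin{equation}\label{eq:kappa}
\kappa(T)=T^{-2}\inf_{g\in\mathcal G}\big\la\gamma_0^2(1+D_0\Gamma_g)^2\big\ra,
\qquad\Gamma_g=\sum_x\tau_xg .
\end{equation}
Here $\mathcal G$ is the linear span of the spaces
$C_c^\infty((0,\infty)^\Lambda)$, with $\Lambda$ a finite interval. We show in
Section \ref{sec:gamma} that $\kappa$ is continuous on $(0,\infty)$ and bounded
above and below by positive constants. Put $\Phi(T)=\int_0^T\kappa$ and
$\T=\R/\mathbb Z$.

Fix any sequence of pairs $(\ve,N)$ with $\ve\to0$ and $N\to\infty$.

\begin{ass}\label{a3}
The initial law has relative entropy at most $CN$ with respect to $m_{\ve,1}$.
There is $e^{\rm in}\in L^2(\T)$ such that
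$N^{-1}\sum_xG(x/N)e_x\to\int Ge^{\rm in}$ in probability for all $G\in C(\T)$.
\end{ass}

Local Gibbs states with a continuous positive profile satisfy this.

\begin{thmm}\label{thm:heat}
Under Assumptions \ref{a1}--\ref{a3}, for every $t>0$ and $G\in C(\T)$,
\[
\frac1N\sum_xG(x/N)\,e_x(N^2\ve^{-2}t)\longrightarrow
\int_\T G(u)\,\bar e(T(t,u))\,du
\]
in probability, where $T\ge0$ is the unique weak solution in
$L^2_{\rm loc}([0,\infty)\times\T)$ of
\begin{equation}\label{eq:heat}
\partial_t\bar e(T)=\partial_u^2\Phi(T)=\partial_u\big(\kappa(T)\partial_uT\big),
\qquad \bar e(T(0,\cdot))=e^{\rm in}.
\end{equation}
\end{thmm}

We use the version of $\bar e(T)$ that is weakly continuous in time. The proof
also gives Fourier's law: the rescaled current converges to
$-\partial_u\Phi(T)$ as a space-time distribution.

For the process in equilibrium under $m_{\ve,T}$, define
\[
\kappa_{\ve,N,\lambda}(T)=\frac{\ve^2}{NT^2}\int_0^\infty e^{-\lambda t}\,
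\E\big(\mathcal J(t)\mathcal J(0)\big)\,dt .
\]

\begin{thmm}\label{thm:GK}
Under Assumption \ref{a1}, for every $T>0$,
$\ve^{-2}\kappa_{\ve,N,\lambda}(T)\to\kappa(T)$ as $\ve\to0$, $N\to\infty$ and
$\lambda/\ve^2\downarrow0$, with no other relation between the parameters.
\end{thmm}

\begin{rem}
The sequence is arbitrary, so both theorems allow $N\to\infty$ first. In
particular the Green--Kubo conductivity, obtained by letting $N\to\infty$ and
then $\lambda\to0$, is $\ve^2(\kappa(T)+o(1))$, and it is positive for small
$\ve$. For our potentials, this is the conjecture of \cite[Section 4]{BHLLO}.
\end{rem}

\begin{rem}
The statement one would like is the heat equation at fixed $\ve$, and it is not
proved here. The term $w_\ve$ in Proposition \ref{prop:FD} contains an error of
order $\ve$ that we do not know how to remove. Also, the finite volume theorem
of \cite{LO} allows any lattice dimension and other couplings $V$, whereas we
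use the dimension one in Sections \ref{sec:mom} and \ref{sec:gamma}.
\end{rem}

\section{Proof of the main theorems}\label{sec:proof}

We prove Theorems \ref{thm:heat} and \ref{thm:GK} assuming Propositions
\ref{prop:FD} and \ref{prop:LE}.

\subsection{Decompositions of the current}
Let $\Pi_x$ be the average over the rotations of $p_x$, and $\Pi=\prod_x\Pi_x$.
Let $|w|_*$ be the supremum of $|w|$ over the rotations of all the momenta.
A smooth local function $w$ with $\Pi w=0$ can be written as
\begin{equation}\label{eq:psi}
w=\sum_yX_y\psi_y,\qquad\psi_y=X_y^{-1}(1-\Pi_y)\prod_{y'<y}\Pi_{y'}w,
\end{equation}
where $X_y^{-1}$ is the primitive of zero mean in the angle of $p_y$. We have
$|\psi_y|\le C|w|_*$ and $m_T(\psi_y^2)\le m_T(w^2)$, and $\psi_y=0$ when
$p_y=0$. The function $\Psi[w]=\sum_y\tau_{-y}\psi_y$ is linear in $w$, and
\[
\Psi[\tau_xw]=\Psi[w],\qquad\sum_x\tau_xw=\sum_xX_x\tau_x\Psi[w].
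\]

Write $\ee=1+\sum_{|y|\le n_0}e_y$, with $n_0$ large enough for the local
functions at hand, and $\ee_x=\tau_x\ee$. Set
\[
\mm_y=(1+|q_y|)^{-3}|p_y|^2+(1+|p_y|)^{-3}|q_y|^2 .
\]
A continuous local function $F$ is \emph{tame} if for every $\eta>0$
\[
|F|\le\eta\,\ee^2+C_\eta\,\ee\Big(1+\sum_{|y|\le n_0}\mm_y\Big).
\]
In that case $|F|\le C\ee^2$, $\bar F$ is continuous, and $m_T(|F|)=o(T^2)$ as
$T\to\infty$.

Let $h_0(k)=k$ and $h_1(k)=1-e^{-k}$, so that
\[
h_s'=1-sh_s,\qquad\bar h_s(T)=\frac T{1+sT},\qquad s=0,1.
\]
Put $\kappa_\infty=1/(\sigma^2c_\infty)$ under Assumption \ref{a2}, and
$\kappa_\infty=0$ otherwise.

A \emph{decomposition with coefficient $\alpha\in\R$} is a family $\vf_\ve$ of
smooth functions of a fixed finite set of sites, defined for small $\ve$, with
the following properties. With $h=\kappa_\infty h_0+\alpha h_1$, the function
\begin{equation}\label{eq:FD}
w_\ve:=j_0+L\vf_\ve-\ve\big(h(k_0)-h(k_1)\big)\quad\text{satisfies}\quad\Pi w_\ve=0 .
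\end{equation}
Moreover, for some smooth $w_0$, the quantities $\ve|\vf_\ve|$,
$\ve|\nabla\vf_\ve|$, $|w_0|$ and $\ve^{-1}|w_\ve-w_0|$ are bounded by a
polynomial independent of $\ve$. The decomposition is \emph{tame} if in addition
\[
\ve|\vf_\ve|+|X_y\vf_\ve|+\ve^{-1}|w_\ve-w_0|\le C\ee\quad\text{for all }y,
\qquad w_0^2\text{ is tame}.
\]
Then $\Psi[w_0]^2$ is tame too. Define $\alpha(T)$ by
$\kappa_\infty+\alpha(T)\bar h_1'(T)=\kappa(T)$.

\begin{prop}\label{prop:FD}
For all $T,\delta>0$ there is a decomposition with coefficient $\alpha(T)$ such
that $m_T(\Psi[w_0]^2)\le\delta$. Under Assumption \ref{a2} it can be chosen
tame, and every $\alpha\in\R$ is the coefficient of some tame decomposition.
\end{prop}

\subsection{The entropy bound}
In Sections 4.2--4.4 we work under Assumptions \ref{a1}--\ref{a3}, with the
accelerated generator $N^2\ve^{-2}L$, on a time interval $[0,t_0]$. We condition
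the initial law on the compact invariant set $\{H_\ve\le CN\}$. For large $C$
its probability tends to one, so Assumption \ref{a3} is preserved. Set
\[
\av F=\frac1N\sum_x\E\int_0^{t_0}\tau_xF\,dt .
\]

\begin{lem}\label{lem:ent}
There is $C_0$ such that, for any functions $\Psi^l_x$, $1\le l\le m$, that are
smooth in the configuration and piecewise continuous in time,
\[
\E\max_l\int_0^{t_0}\sum_x\Big(\frac1\ve X_x\Psi_x^l-\frac{(\Psi_x^l)^2}{\sigma^2N}\Big)dt
\le C_0+\frac{\log m}N .
\]
In particular,
\begin{equation}\label{eq:basic}
\E\Big|\frac1\ve\int_0^{t_0}\sum_xX_x\Psi_x\,dt\Big|
\le C\Big(\frac1N\E\int_0^{t_0}\sum_x\Psi_x^2\,dt\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\nu$ be $m_{\ve,1}$ conditioned on the invariant set. For smooth $g$,
integration by parts gives
\[
\frac N\ve\,\nu(g^2X_x\Psi_x)\le\frac{N^2\sigma^2}{\ve^2}\nu((X_xg)^2)
+\sigma^{-2}\nu(g^2\Psi_x^2).
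\]
The first terms on the right add up to the Dirichlet form. By the Feynman--Kac
bound \cite[Appendix 1]{KL}, the exponential of $N$ times each integral in the
statement has expectation at most one for the process started from $\nu$. The
entropy inequality gives the first claim. For the second, apply it to
$\pm\lambda\Psi$ and optimise in $\lambda$.
\end{proof}

For a local function $F$ let $F^\ell=(2\ell+1)^{-1}\sum_{|y|\le\ell}\tau_yF$,
and define $T^\ell$ by $\bar e(T^\ell)=(e_0)^\ell$.

\begin{prop}\label{prop:LE}
We have $\av{\ee^2}\le C$ and, for every tame $F$,
\[
\lim_{\delta\to0}\limsup_{\ve,N}\av{\,|F^{\delta N}-\bar F(T^{\delta N})|\,}=0 .
\]
\end{prop}

\subsection{Tightness}
Let $\pi_t=N^{-1}\sum_x\mathcal E_x(t)\delta_{x/N}$. It differs from the
empirical measure of the $e_x$ by $O(\ve)$ in total variation. For smooth
$G(t,u)$ let
\[
J_N(G)=\frac1\ve\int_0^{t_0}\sum_xG(t,x/N)\,j_x\,dt .
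\]
Since $j_x=-(X_x^2+X_{x+1}^2)j_x$, \eqref{eq:basic} and Proposition
\ref{prop:LE} give $\E|J_N(G)|\le C\|G\|_\infty$. By \eqref{eq:cons},
\begin{equation}\label{eq:weak}
\pi_{t_0}(G)-\pi_0(G)-\int_0^{t_0}\pi_t(\partial_tG)\,dt=J_N(\partial_uG)+o(1)
\end{equation}
in $L^1$. Applying \eqref{eq:basic} on the intervals $[t,t+s]$ gives, for smooth
$G(u)$,
\[
\E\int_0^{t_0-s}|\pi_{t+s}(G)-\pi_t(G)|\,dt\le C_G\sqrt s .
\]
The total mass is bounded, so $\pi$ is tight in $L^2([0,t_0];H^{-1}(\T))$.

\subsection{Identification of the limit}
Let $G$ range over a countable $\mathbb Q$-vector space that is dense in
$C^\infty([0,t_0]\times\T)$ and stable under $\partial_u$. Along a subsequence,
$\pi$, $\pi_{t_0}$ and all the $J_N(G)$ converge jointly in law. Call $J(G)$ the
limit of $J_N(G)$. By Proposition \ref{prop:LE}, the limit of $\pi$ has a density
$\bar e(T(t,u))$ with $\E\iint T^2<\infty$. Moreover, jointly with the above,
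\begin{equation}\label{eq:le}
\int_0^{t_0}\frac1N\sum_xG(t,x/N)\tau_xF\,dt\longrightarrow\iint G\,\bar F(T)
\qquad\text{for tame }F.
\end{equation}

Take a tame decomposition and put $\Psi=\Psi[w_0]$. Multiply the translates of
\eqref{eq:FD} by $\ve^{-1}G(t,x/N)$, sum, and integrate in time. By It\^o's
formula, the term $L\vf_\ve$ gives $O(1/N)$ plus a martingale of variance
$O(\av{\ee^2}/N)$. By \eqref{eq:basic}, replacing $w_\ve$ by $w_0$ costs
$O(\ve)$, and shifting the argument of $G$ by $O(1/N)$ in the terms
\eqref{eq:psi} costs $O(1/N)$. Therefore, in $L^1$,
\[
J_N(G)-\int_0^{t_0}\frac1N\sum_x\partial_uG\;h(k_x)\,dt
=\frac1\ve\int_0^{t_0}\sum_xX_x(G\,\tau_x\Psi)\,dt+o(1).
\]
Now take finitely many tame decompositions, with data $(\alpha_i,h^i,\Psi_i)$.
Lemma \ref{lem:ent}, \eqref{eq:le}, Fatou's lemma and monotone convergence give
\begin{equation}\label{eq:var}
\E\sup_{(G_i)}\Big\{\sum_i\Big(J(G_i)-\iint\bar h^i(T)\partial_uG_i\Big)
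-\sigma^{-2}\iint m_T\Big(\big(\textstyle\sum_iG_i\Psi_i\big)^2\Big)\Big\}\le C_0 .
\end{equation}

Use \eqref{eq:var} for a single decomposition, first with $\alpha=0$ and then
with $\alpha=1$. Note that $m_T(\Psi^2)\le C(1+T^2)$, and that it vanishes at
$T=0$. By the Riesz theorem, the distributions
\[
\mathcal R=J+\kappa_\infty\partial_uT,\qquad\mathcal R'=\partial_u\bar h_1(T)
\]
are functions that vanish on $\{T=0\}$ and satisfy
$\E\iint(|\mathcal R|+|\mathcal R'|)<\infty$. The linear term in \eqref{eq:var}
is thus $\sum_i\iint G_i(\mathcal R+\alpha_i\mathcal R')$. By dominated
convergence, the supremum may be taken over all bounded measurable $G_i$.

Fix a compact interval $I\subset(0,\infty)$ and $\delta>0$. By Proposition
\ref{prop:FD} and continuity, $I$ splits into finitely many intervals $I_i$,
each with a tame decomposition such that $m_T(\Psi_i^2)\le\delta$ and
$|\alpha(T)-\alpha_i|\le\delta$ on $I_i$. Choose
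\[
G_i=\delta^{-1/2}\mathbf 1_{\{T\in I_i\}}\operatorname{sign}(\mathcal R+\alpha_i\mathcal R').
\]
This gives
\[
\E\iint_{\{T\in I\}}|\mathcal R+\alpha(T)\mathcal R'|
\le C\sqrt\delta+\delta\,\E\iint|\mathcal R'| .
\]
Hence $\mathcal R=-\alpha(T)\mathcal R'$ on $\{T>0\}$.

The function $\int_0^{T\wedge M}(\kappa-\kappa_\infty)$ is a Lipschitz function
of $\bar h_1(T)$. By the chain rule, its derivative in $u$ is
$-\mathcal R\mathbf 1_{\{T<M\}}$. Letting $M\to\infty$ we get
$J=-\partial_u\Phi(T)$. By \eqref{eq:weak}, $T$ is a weak solution of
\eqref{eq:heat}, and the limit of $\pi_{t_0}$ is its energy profile at time $t_0$.

Finally, let $T,T'$ be two $L^2$ solutions and $z=\Phi(T)-\Phi(T')$. Testing the
difference of the equations with spatial mollifications of
$\int_t^{t_0}z\,ds$ gives $\iint(\bar e(T)-\bar e(T'))z\le0$. Since $\bar e$ and
$\Phi$ are increasing, $T=T'$. As $t_0$ is arbitrary, Theorem \ref{thm:heat}
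follows.\qed

\subsection{The Green--Kubo formula}
Write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of
$L^2(m_{\ve,T})$. By uniform convexity, $m_{\ve,T}$ satisfies a Poincar\'e
inequality with a constant independent of $N$ and $\ve$ \cite{BrL}. Since
$\sum_xm_{\ve,T}(q_x\cdot\partial_{q_x}H_\ve)=2NT$, all local moments are then
uniformly bounded. Conditioning on the outside of a block shows that
expectations of local functions of polynomial growth converge to those under
$m_T$ as $\ve\to0$, uniformly in $N$.

Take the decomposition of Proposition \ref{prop:FD} and let
$\Xi=\sum_x\tau_x\vf_\ve$. Summing \eqref{eq:FD} over the ring,
\[
\mathcal J=-L\Xi+\sum_xX_x\tau_x\Psi[w_\ve],\qquad
\operatorname{Var}\Xi\le C_\delta N\ve^{-2}.
\]
Let $f=(\lambda-L^*)^{-1}\mathcal J$, which has zero mean. From
$\mathcal J=-\sum_xX_x^2\mathcal J$ we get
$\lambda\|f\|^2+\sigma^2\sum_x\|X_xf\|^2\le CN$. Moreover
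\[
(f,\mathcal J)=(\mathcal J,\Xi)-\lambda(f,\Xi)-\sum_x\big(X_xf,\tau_x\Psi[w_\ve]\big).
\]
Hence, for small $\ve$,
\begin{equation}\label{eq:gkerr}
N^{-1}|(f,\mathcal J)-(\mathcal J,\Xi)|\le C_\delta\sqrt\lambda/\ve+C\sqrt\delta .
\end{equation}

The main term can be computed exactly. Let $P=\sum_xx\,\mathcal E_x$, where the
sum runs over a large interval containing the sites of $\vf_\ve$. Then
$AP-\ve\mathcal J$ is a sum of distant currents, which are orthogonal to
$\vf_\ve$ by parity. Since $\Pi P=P$ and
$\Pi A\vf_\ve=\ve(h(k_0)-h(k_1))$,
\begin{align*}
N^{-1}(\mathcal J,\Xi)&=\ve^{-1}(AP,\vf_\ve)=-\big(P,h(k_0)-h(k_1)\big)\\
&=\operatorname{Cov}(k_0,h(k_0))=T^2\bar h'(T)=T^2\kappa(T).
\end{align*}
We used that the $k_x$ are independent exponential variables of mean $T$,
independent of the positions. Since
$\ve^{-2}\kappa_{\ve,N,\lambda}=(f,\mathcal J)/(NT^2)$ and $\delta$ is arbitrary,
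\eqref{eq:gkerr} proves Theorem \ref{thm:GK}.\qed

\section{Commutators and exact currents}\label{sec:comm}

Direct computation gives $[X_x,[X_x,A]]=-A_x$, that is,
\begin{equation}\label{eq:Ax}
A_x\zeta=-AX_x^2\zeta+X_x(2AX_x\zeta-X_xA\zeta).
\end{equation}
It also gives
\begin{equation}\label{eq:R}
[A_x,A_{x+1}]=\ve R_x,\qquad
R_x=\nabla^2V(r_x)p_x\cdot\partial_{p_{x+1}}-\nabla^2V(r_x)p_{x+1}\cdot\partial_{p_x}.
\end{equation}
The field $R_x$ preserves the volume and $k_x+k_{x+1}$.

\begin{lem}\label{lem:ex}
Let $\zeta$ be a smooth function of the positions, the kinetic energies, $p_x$
and $p_{x+1}$. Suppose that it is odd in $p_x$ and odd in $p_{x+1}$. Then
\[
\Pi_x\Pi_{x+1}L(A_{x+1}-A_x)\zeta=\ve\,\Pi_x\Pi_{x+1}R_x\zeta .
\]
\end{lem}

\begin{proof}
The function $A_{x+1}\zeta$ is odd in $p_x$, and every term of $L$ except $A_x$
preserves this parity. So $\Pi_xLA_{x+1}\zeta=\Pi_xA_xA_{x+1}\zeta$. Exchange
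the roles of the two sites, subtract, and use \eqref{eq:R}.
\end{proof}

For $s=0,1$, let $b_s(p)=h_s(k)p/k$, where $k=|p|^2/2$, and
\[
\vf^{(s)}=(A_1-A_0)\frac{b_s(p_0)\cdot b_s(p_1)}{\Delta V(r_0)} .
\]
We have $\Pi(p\otimes b_s)=h_s\mathrm{Id}$ and $\Pi\nabla b_s=h_s'\mathrm{Id}$.
Lemma \ref{lem:ex} and $h_s'=1-sh_s$ give, for every $\ve$,
\begin{equation}\label{eq:base}
\Pi L\vf^{(s)}=\ve\big(h_s(k_0)h_s'(k_1)-h_s(k_1)h_s'(k_0)\big)
=\ve\big(h_s(k_0)-h_s(k_1)\big).
\end{equation}

Let $\zeta$ be a function of the sites $0,1$ that is odd in each momentum.
Integration by parts and parity give
\begin{equation}\label{eq:flux}
\mu\big(j_0(A_1^0-A_0^0)\zeta\big)=\mu\big(\zeta\;p_0\cdot\nabla^2V(r_0)p_1\big).
\end{equation}
In particular, at $\ve=0$,
\begin{equation}\label{eq:theta}
\mu(j_0\vf^{(s)})=\theta_s(a_0)\theta_s(a_1),\qquad
\theta_s(a):=\mu\big(h_s(k_0)\,\big|\,e_0=a\big).
\end{equation}
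Note that $\theta_1\le\theta_0\asymp a$. Differentiating
$Z\theta_s=2\pi\int_{\{U\le a\}}h_s(a-U)\,dq$ gives
\begin{equation}\label{eq:Ztheta}
(Z\theta_s)'=Z(1-s\theta_s).
\end{equation}

\section{Moments and local equilibrium}\label{sec:mom}

We prove Proposition \ref{prop:LE}. Recall that $\sum_xe_x\le CN$. We use two
facts repeatedly. First,
\begin{equation}\label{eq:LF}
|\av{LF}|\le2\ve^2N^{-3}\sup\Big|\sum_x\tau_xF\Big| ,
\end{equation}
the supremum being over the invariant set. Second, if $\Pi_x\Pi_{x+1}w=0$, then
$w=X_x\psi+X_{x+1}\psi'$ with $|\psi|+|\psi'|\le C|w|_*$. So by \eqref{eq:basic}
\begin{equation}\label{eq:w}
|\av w|\le C\ve N^{-1}\av{|w|_*^2}^{1/2}.
\end{equation}
Neither fact requires $F$ or $w$ to be local.

\subsection{The second moment}
Let
\[
Q=\frac1N\Big(\frac{k_0}2+\sum_{i=1}^{N-1}\Big(1-\frac iN\Big)k_{-i}\Big),\qquad
\zeta=\tfrac12Q\,p_0\cdot p_1,\qquad\vf=(A_1-A_0)\zeta .
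\]
We have $|Q|+|LQ|\le C$, $|A_xQ|\le C\ee_x/N$ and $\ee\le CN$. It follows that
$|\vf|+|L\vf|\le C\ee$. With $k^{\rm av}=N^{-1}\sum_xk_x$,
\begin{align*}
\Pi_0\Pi_1R_0\zeta&=Q(k_0-k_1)+N^{-1}\big(N^{-1}-\tfrac12\big)k_0k_1,\\
Q-\tau_{-1}Q&=N^{-1}\big(\tfrac12k_0+\tfrac12k_{-1}-k^{\rm av}\big).
\end{align*}
Summation by parts therefore gives
\[
\sum_x\tau_x\Pi_0\Pi_1R_0\zeta
=\frac1N\sum_x\Big(\frac{k_x^2}2+\frac{k_xk_{x+1}}N\Big)-(k^{\rm av})^2 .
\]
Apply Lemma \ref{lem:ex}, \eqref{eq:LF} with $F=\vf$, and \eqref{eq:w} with
$w=L\vf-\Pi_0\Pi_1L\vf$. We obtain
\begin{equation}\label{eq:k2}
\av{k_0^2}\le C+C\av{\ee^2}^{1/2}.
\end{equation}

Next,
\[
L(e_0\,q_0\cdot p_0)=e_0\big(2k_0-q_0\cdot\nabla U(q_0)-\sigma^2q_0\cdot p_0\big)+O(\ve\ee^2).
\]
Use $q\cdot\nabla U\ge U$, $|q_0\cdot p_0|\le C\sqrt{e_0k_0}$, Young's inequality
and \eqref{eq:LF}. They give $\av{e_0^2}\le C(1+\av{k_0^2}+\ve\av{\ee^2})$.
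Since $\av{\ee^2}$ is finite and at most $C(1+\av{e_0^2})$, this and
\eqref{eq:k2} prove $\av{\ee^2}\le C$.

\subsection{Large energies}
Let $\mathsf n(z)=z/\sqrt{1+|z|^2}$, so that
$\nabla\mathsf n\ge(1+|z|)^{-3}\mathrm{Id}$. Let $\vartheta\ge0$ be smooth, equal
to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For $|y|\le n_0$ put
\[
F=\big(\mathsf n(q_y)\cdot p_y-\mathsf n(p_y)\cdot\nabla U(q_y)\big)\,\ee\,\vartheta(\ee/M).
\]
Let $\ee'$ be defined like $\ee$, with one more site on each side. Then
\[
LF\ge c\,\mm_y\,\ee\,\vartheta(\ee/M)-C(\ee')^{3/2}\mathbf 1_{\{\ee'\ge M/2\}}-C\ve(\ee')^2 .
\]
By \eqref{eq:LF},
$\limsup\av{\mm_y\ee\mathbf 1_{\{\ee\ge M\}}}\le CM^{-1/2}$. So every tame $F$
satisfies
\[
\lim_{M\to\infty}\limsup_{\ve,N}\av{|F|\mathbf 1_{\{\ee\ge M\}}}=0,\qquad
\lim_{M\to\infty}\sup_T\frac{m_T(|F|\mathbf 1_{\{\ee\ge M\}})}{1+T^2}=0 .
\]
It is therefore enough to prove Proposition \ref{prop:LE} for bounded
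continuous $F$.

\subsection{One block}
Pass to a subsequence along which $t_0^{-1}\av\cdot$ converges weakly to a
probability measure $\mathsf P$ on the infinite chain. Let $\zeta$ range over a
bounded subset of $C_c^\infty$ of a block containing $x-1,\dots,x+2$. By
\eqref{eq:basic}, \eqref{eq:Ax} and \eqref{eq:LF},
\[
|\av{X_x\zeta}|+|\av{A_x\zeta}|\le C\ve/N .
\]
The functions $A_x\zeta$ and $A_{x+1}\zeta$ also stay in such a set. So
\eqref{eq:R} gives $|\av{R_x\zeta}|\le C/N$. Thus $\mathsf P$ is invariant under
the flows of all the $X_x$, $A_x^0$ and $R_x$.

Since $V$ is harmonic, the $X_x$ and $R_x$ inside a block of $n$ sites generate
the unitary group of the momenta in $\mathbb C^n$, which is transitive on
spheres. By Schoenberg's theorem \cite{Sch}, given the positions and
$T=\lim_\ell(k_0)^\ell$, the momenta are independent centred Gaussians with
covariance $T\,\mathrm{Id}$.

The variable $T$ is unchanged by the flow of $A_x^0$, so $\mathsf P(\cdot|T)$ is
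invariant under this flow. Testing with $p_x\,g(q)$ shows that
$T\partial_{q_x}g-g\nabla U(q_x)$ has zero mean for every local
$g\in C_c^\infty$. Hence $\mathsf P(\cdot|T)=m_T$, also when $T=0$. By the law
of large numbers,
\begin{equation}\label{eq:1b}
\lim_{\ell\to\infty}\limsup_{\ve,N}\av{|F^\ell-\bar F(T^\ell)|}=0 .
\end{equation}

\subsection{Two blocks}
Let $1\le x\le N-2$ and $\vf=h_1(k_0)\tau_x\vf^{(1)}$. By Lemma \ref{lem:ex},
\[
\Pi_x\Pi_{x+1}L\vf=\ve\,h_1(k_0)\big(h_1(k_x)-h_1(k_{x+1})\big).
\]
Also $|\vf|+|L\vf|\le C(\ee_0+\ee_x)$. By \eqref{eq:LF} and \eqref{eq:w}, the
even function $x\mapsto\av{h_1(k_0)h_1(k_x)}$ has increments $O(1/N)$ away from
$x=0$. Expanding the square, for $F=h_1(k_0)$ we get
\[
\av{(F^\ell-\tau_yF^\ell)^2}\le C/\ell+C(|y|+\ell)/N .
\]
Now use \eqref{eq:1b} for this $F$, the strict monotonicity of $\bar h_1$, and
the second moment bound. They give
\[
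\lim_{\ell\to\infty}\limsup_{\delta\to0}\limsup_{\ve,N}\sup_{|y|\le\delta N}
\av{|(e_0)^\ell-\tau_y(e_0)^\ell|}=0 .
\]
Averaging over $y$ and using \eqref{eq:1b} again proves Proposition
\ref{prop:LE}.\qed

\section{Structure of $\gamma^2$ and closed forms}\label{sec:gamma}

Let $\Omega=\R^4\setminus\{0\}$. On a single energy shell, the fields $X_x$,
$A_x^0$, $C_x=[X_x,A_x^0]$ and $[C_x,A_x^0]$ span the tangent space. Indeed, if
$p_x\ne0$ the first three are independent. If $p_x=0$, then $A_x^0$ and $C_x$
span the momentum directions, and $[C_x,A_x^0]q_x=2\nabla U(q_x)^\perp\neq0$.

\begin{lem}\label{lem:gamma}
The equation $-L_0W_0=j_0$ has a unique smooth solution on $\Omega^2$ with
$\mu(W_0)=0$. The function $\gamma^2$ is smooth on $(0,\infty)^2$, and
$\gamma^2(a_0,a_1)\asymp a_0a_1$.
\end{lem}

\begin{proof}
For radial $U$ the first claim is in \cite{LO}. In general, by \eqref{eq:Ax} and
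the spanning just shown, $L_0$ and $L_0^*$ satisfy H\"ormander's condition on
each product of two shells. This manifold is compact and connected. A function
in either kernel is annihilated by the $X_x$, hence by $A^0$ and by the $A_x^0$,
so it is constant. The subelliptic estimate \cite{Ho} holds locally uniformly
in the energies. Thus $L_0$ is invertible on functions of zero mean, with
locally uniform bounds in every Sobolev norm. Difference quotients in the
energies give joint smoothness.

We have
\[
\gamma^2=\sigma^2\sum_{x=0,1}\mu((X_xW_0)^2)=\sum_{x=0,1}\mu(X_xj_0\,X_xW_0).
\]
So $\gamma^2\le Ca_0a_1$ by \eqref{eq:cons}. For the lower bound, take
\[
\vf=(A_1^0-A_0^0)(p_0\cdot p_1)=p_1\cdot\nabla U(q_0)-p_0\cdot\nabla U(q_1).
\]
By \eqref{eq:flux}, $\mu(j_0\vf)=\mu(k_0k_1\Delta V)\ge ca_0a_1$. On the other
hand,
\[
-L_0^*\vf=p_1\cdot(\nabla^2U(q_0)-\nabla^2U(q_1))p_0+\sigma^2\vf
\]
is annihilated by $\Pi$ and is bounded by $C\sqrt{a_0a_1}$. Hence
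$\mu(j_0\vf)=-\mu(W_0L_0^*\vf)\le C\gamma\sqrt{a_0a_1}$.
\end{proof}

A \emph{cycle} in an interval $\Lambda$ is a family $(\omega_x)_{x,x+1\in\Lambda}$
in $C_c^\infty((0,\infty)^\Lambda)$ such that $\sum_x\la\omega_xD_xg\ra=0$ for
all smooth $g$. This condition does not depend on $T$. Let $\mathcal F$ be the
linear span of the functions $\sum_x\tau_{-x}\omega_x$ obtained from cycles.
Every $\omega\in\mathcal F$ satisfies $\la\omega D_0\Gamma_g\ra=0$ and, taking
$g=\sum_yya_y$ in the definition, $\la\omega\ra=0$.

Let $\mathcal H$ be the Hilbert space with norm $\|\xi\|^2=\la\gamma_0^2\xi^2\ra$.
Let $\mathcal H_0$ be the closure of $\{D_0\Gamma_g:g\in\mathcal G\}$ in it.
Since $\la\gamma_0^{-2}\ra<\infty$, the elements of $\mathcal H$ are integrable.

\begin{prop}\label{prop:closed}
If $\xi\in\mathcal H$ and $\la\xi\omega\ra=0$ for all $\omega\in\mathcal F$,
then $\xi-\la\xi\ra\in\mathcal H_0$.
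\end{prop}

\begin{proof}
We may assume $\la\xi\ra=0$. Constants in this proof may depend on $T$ and $\xi$.

\emph{Step 1: a primitive.} Let $S_x=a_1+\dots+a_x$ and
$\xi_x=\la\tau_x\xi\,|\,a_1,\dots,a_n\ra$ for $1\le x<n$. Denote by $D_x^*$ the
adjoint of $D_x$. For a test function $\chi$ and $x\neq y$, the pair
$\omega_x=D_y^*\chi$, $\omega_y=-D_x^*\chi$ is a cycle. So $D_x\xi_y=D_y\xi_x$
in the sense of distributions. On almost every simplex $\{S_n=S\}$ there is
therefore $F\in W^{1,1}_{\rm loc}$ with $D_xF=\xi_x$, and $F$ can be chosen
measurable in $S$.

\emph{Step 2: its size.} Let $O=\max_{x,y}|\sum_{x\le i<y}\xi_i|$ be the
oscillation of the partial derivatives of $F$. By Jensen's inequality and the
ergodic theorem, $\la O\ra=o(n)$. We claim that, for $S\le2\bar e(T)n$,
\begin{equation}\label{eq:cheeger}
\big\la\,|F-\la F|S\ra|\;\big|\,S\big\ra\le C\sqrt n\,\la O|S\ra .
\end{equation}
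By truncation, cut-off near the faces and mollification, we may take $F$ smooth.

Given $S_n=S$, the energies have the law of
\[
a_x=U(q_x)+k_{\rm tot}|z_x|^2/|z|^2,\qquad k_{\rm tot}=S-\sum_yU(q_y).
\]
Here $z$ is a standard Gaussian vector in $\R^{2n}$, and $q$ is independent of
$z$, with density proportional to $(k_{\rm tot})_+^{n-1}$. The Hessian of minus
the logarithm of this density is at least $c(n-1)/S\ge c'$. For a probability
density $e^{-\mathsf W}$ with $\nabla^2\mathsf W\ge c'$, the isoperimetric
inequality of \cite{BaL} gives $\E|F-\E F|\le C(c')\,\E|\nabla F|$, in any
dimension. In our case
\[
|\nabla_qF|\le C\sqrt S\,O,\qquad|\nabla_zF|\le2S\,O/|z| .
\]
Since $|z|$ is independent of the energies, \eqref{eq:cheeger} follows.

Normalise $F$ by $\la F|S_n\ra=0$ on $\{S_n\le2\bar e(T)n\}$. By
\eqref{eq:cheeger} there is $M=o(n^{3/2})$ such that
$\mathcal A=\{S_n\le2\bar e(T)n,\ |F|<M\}$ has probability tending to one. Put
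\[
\hat F=\mathbf 1_{\{S_n\le2\bar e(T)n\}}\max(-M,\min(F,M)),\qquad
\text{so that}\quad D_x\hat F=\mathbf 1_{\mathcal A}\xi_x .
\]

\emph{Step 3: the boundary terms.} Fix a small $\delta>0$. For
$\delta n\le l\le2\delta n$, let $\Lambda=\{l,\dots,n+1-l\}$. Write
$\la\cdot\ra_\Lambda$ for the expectation given the energies in $\Lambda$, and
let $g=\la\hat F\ra_\Lambda$. We have
\[
\partial_{a_l}=Y+\sum_{x<l}\frac{S_x}{S_{l-1}}D_x,\qquad
Y=\sum_{x<l}\frac{a_x}{S_{l-1}}\partial_{a_x}.
\]
The divergence of $Y$ with respect to the product measure is
\[
S_{l-1}^{-1}\Big(\sum_{x<l}\big(1+a_x\rho'(a_x)/\rho(a_x)\big)-1\Big).
\]
The summands are independent, centred and square integrable, so its $L^1$ norm
is at most $Cl^{-1/2}$. There are no boundary terms, because $Y$ is tangent to
the faces. Integrating $Y$ by parts gives
\[
|\partial_{a_l}g|\le CMl^{-1/2}+\sum_{x<l}\la|D_x\hat F|\ra_\Lambda .
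\]
Now $\la\gamma_x^{-2}\ra_\Lambda\le C$ for $x<l-1$, and
$\la\gamma_{l-1}^{-2}\ra_\Lambda\le C/a_l$. By the Schwarz inequality,
\[
\la a_l(\partial_{a_l}g)^2\ra\le\frac{CM^2}l
+Cl\sum_{x\le2\delta n}\la(1+a_l)\mathbf 1_{\mathcal A}\gamma_x^2\xi_x^2\ra .
\]
On $\mathcal A$, the average of $1+a_l$ over $l$ is at most $C/\delta$. So the
average over $l$ of the right side is at most $o(n^2)+C\delta n^2$. The same
holds at the other end of $\Lambda$. We fix $l$ for which both ends satisfy this
bound, with a larger $C$.

\emph{Step 4: conclusion.} The function $g$ is bounded, and all the terms of
$D_0\Gamma_g$ are in $\mathcal H$. Multiply $g$ by $\prod_{x\in\Lambda}\chi(a_x)$,
where $\chi\in C_c^\infty(0,\infty)$ increases to one and
$\la a_0\chi'(a_0)^2\ra\to0$, and then mollify. This shows that
$D_0\Gamma_g\in\mathcal H_0$.

By Step 3, the two boundary terms of $|\Lambda|^{-1}D_0\Gamma_g$ have norm at most
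$C\sqrt\delta+o(1)$. The remaining part is
\[
|\Lambda|^{-1}\sum_{x,x+1\in\Lambda}\tau_{-x}\la\mathbf 1_{\mathcal A}\tau_x\xi\ra_\Lambda .
\]
The variables $\gamma_x^2(\tau_x\xi)^2$ are identically distributed and
integrable, so $\mathbf 1_{\mathcal A}$ can be removed with an error $o(1)$. By
martingale convergence, what is left tends to $\xi$ in $\mathcal H$. Thus
$\operatorname{dist}(\xi,\mathcal H_0)\le C\sqrt\delta$ for every $\delta$.
\end{proof}

\begin{lem}\label{lem:dual}
The function $\kappa$ is continuous and $c\le\kappa\le C$. Suppose that
$\omega^0=\sum_{s=0,1}\alpha_s\theta_s(a_0)\theta_s(a_1)$ with
$\sum_s\alpha_s\bar h_s'(T)=\kappa(T)$. Then
\begin{equation}\label{eq:approx}
\inf_{g\in\mathcal G,\ \omega\in\mathcal F}
\Big\|1+D_0\Gamma_g-\frac{\omega^0+\omega}{\gamma_0^2}\Big\|=0 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:Ztheta},
\[
\la\theta_s(a_0)\theta_s(a_1)D_0g\ra=\la(\theta_s(a_1)-\theta_s(a_0))g\ra .
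\]
Summing over translations, $\la\omega^0D_0\Gamma_g\ra=0$. Also
$\la\omega^0\ra=\sum_s\alpha_s\bar h_s^2=T^2\kappa$, since
$\bar h_s^2=T^2\bar h_s'$.

Let $\xi^*\in\mathcal H_0$ minimise $\|1+\xi^*\|$. Then $1+\xi^*\perp\mathcal H_0$
and $\la\gamma_0^2(1+\xi^*)\ra=T^2\kappa$. So $1+\xi^*-\omega^0/\gamma_0^2$ is
orthogonal to $\mathcal H_0+\R$. By Proposition \ref{prop:closed} it lies in the
closure of $\gamma_0^{-2}\mathcal F$. This is \eqref{eq:approx}.

For $\omega\in\mathcal F$ and $g\in\mathcal G$ we have
$\la(\theta_0(a_0)\theta_0(a_1)+\omega)(1+D_0\Gamma_g)\ra=T^2$. By the Schwarz
inequality,
\[
\kappa(T)\ge\sup_{\omega\in\mathcal F}
\frac{T^2}{\la\gamma_0^{-2}(\theta_0(a_0)\theta_0(a_1)+\omega)^2\ra}.
\]
Taking $\omega=0$ here and $g=0$ in \eqref{eq:kappa} gives $c\le\kappa\le C$.
The approximation above, with $\alpha_0=\kappa$ and $\alpha_1=0$, shows that
equality holds. So $\kappa$ is both a supremum and an infimum of continuous
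functions of $T$, and hence it is continuous.
\end{proof}

\section{Hypoellipticity and the correctors}\label{sec:corr}

It remains to lift cycles to the microscopic dynamics with no remainder. Let
$\Lambda$ be an interval with at least two sites, and let $q_\partial\in\R^4$ be
the positions of its two outer neighbours. Put
$\mathcal M=\Omega^\Lambda\times\R^4$. Let $H_\ve^\Lambda$ be the sum of the
terms of $H_\ve$ that involve $\Lambda$. For $x\in\Lambda$, the fields $A_x$ and
$X_x$ preserve the volume, $q_\partial$ and $H_\ve^\Lambda$, and they map
$C_c^\infty(\mathcal M)$ to itself.

\begin{lem}\label{lem:div}
Let $F\in C_c^\infty(\mathcal M)$.
\begin{enumerate}
\item If $F$ is orthogonal to all functions of $((e_x)_{x\in\Lambda},q_\partial)$,
then $F=\sum_{x\in\Lambda}(A_x^0\zeta_x+X_x\zeta_x')$ with
$\zeta_x,\zeta_x'\in C_c^\infty(\mathcal M)$.
\item If, for all small $|\ve|$, $F$ is orthogonal to all functions of
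$(H_\ve^\Lambda,q_\partial)$, then
$\ve F=\sum_{x\in\Lambda}(A_x\zeta_x+X_x\zeta_x')$, where $\zeta_x,\zeta_x'$ stay
in a bounded subset of $C_c^\infty(\mathcal M)$ as $\ve\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
We recall a standard fact. Suppose that a smooth, compactly supported function
has zero integrals along the fibres of a submersion, and that the fibres over a
compact set of base points are connected. Then, over a neighbourhood of that
set, the function is the divergence of a smooth, compactly supported field
tangent to the fibres. To see this near one base point, cover the support by a
connected finite family of coordinate boxes and split the function accordingly.
Move the fibre integral of each piece to a fixed box, using bump functions in
the overlaps, and then integrate in each box. A partition of unity in the base
completes the argument.

If divergence free fields $Z_i$ span the tangent spaces of the fibres, the
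function therefore equals $\sum_iZ_i\zeta_i$. Moreover
$[Z,Z']\zeta=Z(Z'\zeta)-Z'(Z\zeta)$. With the spanning property of Section
\ref{sec:gamma}, this proves (1).

For (2), use the map $(\ve,H_\ve^\Lambda,q_\partial)$ on $\R\times\mathcal M$,
near $\ve=0$. At $\ve=0$ its fibres are connected, since they are bundles of
products of shells over an open simplex. Take for the $Z_i$ the iterated
brackets of the $A_x$, $X_x$ and $R_x$ inside $\Lambda$ that contain at most one
field $R_x$.

We check that they span at $\ve=0$. Those with no $R_x$ span the directions
tangent to the shells. A bracket $[Z,[Z',R_x]]$ with such $Z,Z'$ changes only
$e_x$ and $e_{x+1}$, and it changes $e_{x+1}$ at the rate
$ZZ'(p_{x+1}\cdot\nabla^2V(r_x)p_x)$; similarly for shorter brackets. If
$p_x\ne0$, then $p_x$ and $X_xp_x$ span $\R^2$. If $p_x=0$, then $A_x^0p_x$ and
$C_xp_x$ span $\R^2$. The same holds at $x+1$, and $\nabla^2V\neq0$. So at every
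point one of these rates is non-zero.

The $Z_i$ therefore span on compact sets for small $\ve$, and
$F=\sum_iZ_i\zeta_i$ with $\zeta_i$ smooth in $\ve$. Multiply by $\ve$ and use
\eqref{eq:R}.
\end{proof}

We need two more identities. By \eqref{eq:cons}, every smooth local function $g$
of the energies satisfies
\begin{equation}\label{eq:Lg}
L_*g=\sum_xj_xD_xg-A^0\sum_xv_x\partial_{a_x}g .
\end{equation}
Also, if $\Pi L_0\chi=0$ and $F$ depends only on positions and kinetic energies,
then
\begin{equation}\label{eq:orth}
\mu(\chi A^0F)=-\mu(F\,\Pi L_0\chi)=0 .
\end{equation}

\begin{lem}\label{lem:exact}
Let $\chi\in C_c^\infty(\Omega^\Lambda)$ satisfy $\Pi L_0\chi=0$, and suppose that
$(\mu(\chi j_x))_{x,x+1\in\Lambda}$ is a cycle. For every $\eta\in C_c^\infty(\R^4)$
there is a bounded family $\chi_\ve'$ in $C_c^\infty(\mathcal M)$ such that, for
small $\ve$,
\[
\Pi L\big(\eta(q_\partial)\chi+\ve\chi_\ve'\big)=0 .
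\]
\end{lem}

\begin{proof}
The term $\chi A\eta$ is linear in the outer momenta, so $\Pi$ annihilates it.
Thus $\Pi L(\eta\chi)=\ve F$, where $F=\eta\,\Pi L_*\chi\in C_c^\infty(\mathcal M)$
does not depend on $\ve$. Since
$\ve F=\eta\,\Pi\sum_{x\in\Lambda}A_x\chi$, the function $F$ satisfies the
hypothesis of Lemma \ref{lem:div}(2), by continuity also at $\ve=0$.

It also satisfies that of (1). Indeed, let $g$ be a function of the energies in
$\Lambda$, fix $q_\partial$, and use \eqref{eq:Lg} with the outer momenta set to
zero. The two boundary currents then have the form $A^0$ applied to a function
of the positions. By \eqref{eq:orth} and the cycle condition,
\[
\int gL_*\chi=-\int\chi L_*g=-\sum_{x,x+1\in\Lambda}\int\chi j_xD_xg=0 .
\]

Write $F=\sum_x(A_x^0\zeta_x+X_x\zeta_x')$ by (1). Then
\[
F-\sum_x(A_x\zeta_x+X_x\zeta_x')=\ve F',
\]
where $F'\in C_c^\infty(\mathcal M)$ does not depend on $\ve$ and satisfies the
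hypothesis of (2). Applying (2) to $F'$, we get
$F=\sum_x(A_x\hat\zeta_x+X_x\hat\zeta_x')$ with coefficients bounded in
$C_c^\infty(\mathcal M)$. By \eqref{eq:Ax},
$F=\Pi F=-\Pi L\sum_xX_x^2\hat\zeta_x$. Take $\chi_\ve'=\sum_xX_x^2\hat\zeta_x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:FD}]
For $\alpha\in\R$ let $B_\ve=\kappa_\infty\vf^{(0)}+\alpha\vf^{(1)}$. By
\eqref{eq:base} this is a decomposition with coefficient $\alpha$.

Now let $\alpha=\alpha(T)$ and $\omega^0=\mu(j_0B_0)$. By \eqref{eq:theta},
Lemma \ref{lem:dual} applies to $\omega^0$. Choose $g\in\mathcal G$ and
$\omega=\sum_{i=1}^m\sum_x\tau_{-x}\omega_x^i$, with each $(\omega^i_x)_x$ a
cycle, so that the norm in \eqref{eq:approx} is small. Let
$\Theta\in C_c^\infty((0,\infty)^2)$ take values in $[0,1]$, and let
$W_x=\tau_xW_0$. Put
\[
\chi_0=\Theta(e_0,e_1)\Big(\frac{\omega^0}{\gamma_0^2}W_0-B_0\Big),\qquad
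\chi_i=\sum_x\frac{\omega_x^i}{\gamma_x^2}W_x\quad(1\le i\le m).
\]

These functions are annihilated by $\Pi L_0$, and $\mu(\chi_0j_0)=0$. Moreover
$\mu(W_yj_x)=0$ for $x\ne y$. This is clear if the two bonds are disjoint. If
they are adjacent, averaging $j_x$ over the site that is not in the bond $y$
gives $A^0$ applied to a function of the position of the common site, and
\eqref{eq:orth} applies. So $\mu(\chi_ij_x)=\omega_x^i$, and Lemma
\ref{lem:exact} applies to every $\chi_i$, with cut-offs $\eta_i$. Define
\[
\vf_\ve=B_\ve+\frac g\ve+\sum_xv_x\partial_{a_x}g
+\sum_{i=0}^m\big(\eta_i\chi_i+\ve\chi_{i,\ve}'\big),
\]
where $g$ is evaluated at the energies $(e_x)$.

By \eqref{eq:Lg}, $L$ maps the two terms containing $g$ to
\[
\sum_xj_xD_xg+\ve L_*\sum_xv_x\partial_{a_x}g .
\]
This is odd under the reversal of all momenta, so $\Pi$ annihilates it. Together
with \eqref{eq:base} and Lemma \ref{lem:exact}, this proves \eqref{eq:FD}
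exactly. The polynomial bounds are clear, with
\[
w_0=j_0+L_0B_0+\sum_xj_xD_xg+\sum_iL_0(\eta_i\chi_i).
\]

Let the $\eta_i$ be dilates of a fixed cut-off equal to one near the origin, and
let the dilation tend to infinity. Then $L_0(\eta_i\chi_i)\to L_0\chi_i$ in
$L^2(m_T)$. Since $L_0W_x=-j_x$ and $\Psi$ is shift invariant, $\Psi[w_0]$
converges in $L^2(m_T)$ to
\[
\Psi\Big[\Big(1+D_0\Gamma_g-\frac{\Theta\omega^0+\omega}{\gamma_0^2}\Big)j_0\Big]
+\Psi\big[(1-\Theta)L_0B_0\big].
\]
Both arguments depend on the directions of $p_0$ and $p_1$ only, and
$\mu(j_0^2)\le C\gamma_0^2$. As $\Theta\uparrow1$, the second term tends to zero.
The norm of the first has a limit bounded by a fixed constant times the norm in
\eqref{eq:approx}. Choosing $g$ and $\omega$, then $\Theta$, then the $\eta_i$,
we obtain $m_T(\Psi[w_0]^2)\le\delta$.

It remains to check tameness under Assumption \ref{a2}. In this case
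$j_0=\frac12(q_0\cdot p_1-q_1\cdot p_0)$ and, at $\ve=0$,
$\vf^{(0)}=\frac12(p_1\cdot\nabla U(q_0)-p_0\cdot\nabla U(q_1))$. Hence
\[
j_0+\kappa_\infty L_0\vf^{(0)}=\Big(j_0-\frac{\vf^{(0)}}{c_\infty}\Big)
+\frac{\kappa_\infty}2\,p_0\cdot\big(\nabla^2U(q_0)-\nabla^2U(q_1)\big)p_1 .
\]
The first term is $o(\ee)$, because $\nabla U(q)=c_\infty q+o(|q|)$. For each
$\eta>0$, the second is at most $\eta\ee$ unless $|q_0|$ or $|q_1|$ is below some
constant depending on $\eta$. In that case its square is at most
$C_\eta\ee(\mm_0+\mm_1)$. So the square of the sum is tame.

Next, $|\nabla^lb_1(p)|\le C_l(1+|p|)^{-1-l}$. This gives, at $\ve=0$,
$|L_0\vf^{(1)}|\le C(\mm_0+\mm_1+\ee^{1/2})$, whose square is tame. Also
$|B_\ve|+|X_yB_\ve|+\ve^{-1}|LB_\ve-L_0B_0|\le C\ee$. Thus $B_\ve$ is a tame
decomposition for every $\alpha$.

Finally, each summand of $g$ has compact support in the energies of its own
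sites. By \eqref{eq:cons} and
$|v_x|\le C|q_x|(|q_{x-1}|+|q_x|+|q_{x+1}|)$, the terms $j_xD_xg$ and
$v_x\partial_{a_x}g$ are $O(\ee^{1/2})$, and $L_*(v_x\partial_{a_x}g)=O(\ee)$.
The function $g$ itself is annihilated by every $X_y$. The functions
$\eta_i\chi_i$ and $\chi'_{i,\ve}$ are bounded in $C_c^\infty$, so their images
under $L_0$ and $L_*$ are $O(\ee^{1/2})$. Hence $\vf_\ve$ is tame.
\end{proof}

\appendix
\section{The Gaussian case}

As a check of the constants, let $U(q)=\frac12c_\infty|q|^2$ and
$V(r)=\frac12|r|^2$. Then $A^0j_0=0$, so $W_0=\sigma^{-2}j_0$ and
\[
\gamma_0^2=\frac{a_0a_1}{4c_\infty\sigma^2}=\kappa_\infty\theta_0(a_0)\theta_0(a_1).
\]
By \eqref{eq:Ztheta}, $\la\gamma_0^2D_0\Gamma_g\ra=0$. So $g=0$ is optimal in
\eqref{eq:kappa}, and $\kappa=\kappa_\infty$. The decomposition
$\vf_\ve=\kappa_\infty\vf^{(0)}$ has $w_0=0$; it is the weak coupling analogue
of the exact relation used in \cite{BO05}. Since $\bar e(T)=2T$, equation
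\eqref{eq:heat} becomes $2\partial_tT=\kappa_\infty\partial_u^2T$.

\begin{thebibliography}{99}
\footnotesize

\bibitem{BaL} D. Bakry, M. Ledoux, \emph{L\'evy--Gromov's isoperimetric
inequality for an infinite dimensional diffusion generator}, Invent. Math.
\textbf{123} (1996), 259--281.

\bibitem{Be} C. Bernardin, \emph{Hydrodynamics for a system of harmonic
oscillators perturbed by a conservative noise}, Stochastic Process. Appl.
\textbf{117} (2007), 487--513.

\bibitem{BHLLO} C. Bernardin, F. Huveneers, J. L. Lebowitz, C. Liverani, S. Olla,
\emph{Green--Kubo formula for weakly coupled systems with noise}, Comm. Math.
Phys. \textbf{334} (2015), 1377--1412; arXiv:1311.7384.

\bibitem{BO05} C. Bernardin, S. Olla, \emph{Fourier's law for a microscopic model
of heat conduction}, J. Stat. Phys. \textbf{121} (2005), 271--289.

\bibitem{BO11} C. Bernardin, S. Olla, \emph{Transport properties of a chain of
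anharmonic oscillators with random flip of velocities}, J. Stat. Phys.
\textbf{145} (2011), 1224--1255.

\bibitem{BLR} F. Bonetto, J. L. Lebowitz, L. Rey-Bellet, \emph{Fourier's law: a
challenge to theorists}, Mathematical Physics 2000, Imperial College Press,
2000, 128--150.

\bibitem{BrL} H. J. Brascamp, E. H. Lieb, \emph{On extensions of the
Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. \textbf{22}
(1976), 366--389.

\bibitem{CLO} G. Canestrari, C. Liverani, S. Olla, \emph{Heat equation from a
deterministic dynamics}, Invent. Math. (2026).

\bibitem{DL} D. Dolgopyat, C. Liverani, \emph{Energy transfer in a fast-slow
Hamiltonian system}, Comm. Math. Phys. \textbf{308} (2011), 201--225.

\bibitem{FFL} J. Fritz, T. Funaki, J. L. Lebowitz, \emph{Stationary states of
random Hamiltonian systems}, Probab. Theory Related Fields \textbf{99} (1994),
211--236.

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, \emph{Nonlinear
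diffusion limit for a system with nearest neighbor interactions}, Comm. Math.
Phys. \textbf{118} (1988), 31--59.

\bibitem{Ho} L. H\"ormander, \emph{Hypoelliptic second order differential
equations}, Acta Math. \textbf{119} (1967), 147--171.

\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling Limits of Interacting Particle
Systems}, Springer, 1999.

\bibitem{KOS} T. Komorowski, S. Olla, M. Simon, \emph{The hydrodynamic limit for
the energy transport in a stochastically perturbed harmonic chain of
oscillators}, arXiv:2609.11229.

\bibitem{LO} C. Liverani, S. Olla, \emph{Toward the Fourier law for a weakly
interacting anharmonic crystal}, J. Amer. Math. Soc. \textbf{25} (2012),
555--583.

\bibitem{LOS} C. Liverani, S. Olla, M. Sasada, \emph{Diffusive scaling in energy
Ginzburg--Landau dynamics}, arXiv:1509.06116.

\bibitem{OS} S. Olla, M. Sasada, \emph{Macroscopic energy diffusion for a chain
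of anharmonic oscillators}, Probab. Theory Related Fields \textbf{157} (2013),
721--775.

\bibitem{Sch} I. J. Schoenberg, \emph{Metric spaces and completely monotone
functions}, Ann. of Math. \textbf{39} (1938), 811--841.

\bibitem{Si} M. Simon, \emph{Hydrodynamic limit for the velocity-flip model},
Stochastic Process. Appl. \textbf{123} (2013), 3623--3662.

\bibitem{Va} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with
nearest neighbor interactions II}, Pitman Res. Notes Math. Ser. \textbf{283},
Longman, 1993, 75--128.

\end{thebibliography}
\end{document}
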